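\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}

\begin{document}

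\title{Parshin's conjecture for Artin--Schreier chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Artin--Schreier varieties
$z^p-z=\sum f_i(x_i)+\sum x_ix_{i+1}$ have finite dimensional motives.
Over a finite field their higher Suslin homology is therefore torsion,
and we obtain new cases of Parshin's conjecture and of the
Bloch--Beilinson conjecture on zero-cycles.
\end{abstract}

\section{Introduction}

Let $k$ be a perfect field of characteristic $p>0$. For $n\geq 1$, choose
polynomials $f_1,\dots,f_n\in k[x]$ whose degrees $d_i$ are at least $3$
and prime to $p$, and put
\begin{equation}\label{chain}
F=f_1(x_1)+x_1x_2+f_2(x_2)+x_2x_3+\dots+x_{n-1}x_n+f_n(x_n).
\end{equation}
We call the smooth affine variety
$$X_F:\quad z^p-z=F(x_1,\dots,x_n)$$
an Artin--Schreier chain, and write $r=\prod_i(d_i-1)$. The dimension,
the degrees and the coefficients are otherwise arbitrary. In Voevodsky's
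category $\DM_{gm}(k,\Q)$, the action of $\F_p$ on $z$ splits the motive as
$M(X_F)=\Q\oplus\tilde M(X_F)$.

\begin{theorem}\label{main}
We have $\bigwedge^{(p-1)r+1}\bigl(\tilde M(X_F)[-n]\bigr)=0$. In particular,
the motive of $X_F$ is finite dimensional in the sense of Kimura and
O'Sullivan.
\end{theorem}

The exponent is optimal, because $(p-1)r$ is the middle Betti number of
$X_F$. Finite dimensionality also holds without any condition on the
degrees (Corollary \ref{degenerate}).

Our motivation is the last section of Geisser's paper \cite{descent}. There
homological descent is used to compute the rational Suslin homology of a
variety over a finite field from a smooth hyperenvelope. The computation
rests on the vanishing of higher Suslin homology of smooth varieties, which
is deduced in \cite{suslin} from Parshin's conjecture: $K_i(Y)$ is torsion for
$i>0$ if $Y$ is smooth and projective over a finite field. The conjecture
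holds for curves \cite{harder}. By work of Soul\'e, Geisser and Kahn
\cite{soule,geisser,kahn}, it holds if the motive of $Y$ is finite dimensional
and Tate's conjecture is true for $Y$. The unconditional cases that we know
from the literature concern motives in the tensor category generated by
curves, for which finite dimensionality is a theorem of Kimura
\cite{kimura}. We know no correspondence which places a general
Artin--Schreier chain in this category, and we use none.

\begin{theorem}\label{finite}
Let $k$ be finite and $X=X_F$.
\begin{enumerate}
\item The Suslin homology $H_i^S(X,\Q)$ vanishes for $i>0$.
\item If $j>0$ and $2j\neq n$, then $H^i(X,\Q(j))=0$ for all $i$.
\item If $n$ is odd or $n=2$, then $K_i(X)$ is torsion for all $i>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{parshin}
Let $f,g\in\F_q[x]$ have degrees at least $3$ and prime to $p$. Then
Parshin's conjecture holds for every smooth projective surface birational to
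$$z^p-z=f(x)+xy+g(y).$$
\end{theorem}

Bloch and Beilinson conjecture that the Albanese kernel of a smooth
projective variety over a global field is torsion. Chains of length three
give examples.

\begin{theorem}\label{global}
Let $f,g,h\in\F_q[x]$ have degrees at least $3$ and prime to $p$, and let $K$ be
$\F_q(t)$ or its perfect closure. If $Y$ is a smooth projective surface over
$K$ birational to
$$z^p-z=f(x)+xy+g(y)+ty+h(t),$$
then the degree map $\CH_0(Y)_\Q\to\Q$ is an isomorphism.
\end{theorem}

To prove Theorem \ref{main}, we replace the variables in \eqref{chain} by
$m\times m$ matrices. The $m$th exterior power of the motive becomes the
motive of an exponential sum over a space of matrices. For $m>r$ this sum
vanishes, because its variables can be summed out linearly, one group of
diagonals at a time.

For $n=1$ this is the classical proof that the $L$-function of
$\sum\psi(f(x))$ is a polynomial. For $n>1$ we use that the Fourier transform
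commutes with Springer's resolution, a fact which goes back to Springer and
which we use in the form given by Hotta--Kashiwara and Brylinski
\cite{hk,brylinski}. Sheaves on matrices attached to sheaves on the line are due
to Laumon \cite{laumon2}. The analytic counterpart of the first step is the
use of the Harish-Chandra--Itzykson--Zuber formula in chains of random
matrices \cite{mehta}, where band matrices like those of the second step
also occur \cite{beh}. The motivic Fourier transform is developed in
\cite{chs,zhou}, and motivic Springer theory in \cite{es}; we prove the parts
that we need.

We do not prove Parshin's conjecture in general, and it remains open even for
surfaces. The argument uses that the variables in \eqref{chain} are coupled
bilinearly along a path, and we have not been able to remove this hypothesis.

\section{Artin--Schreier motives and Springer's resolution}

Schemes are separated and of finite type over $k$. Let $E=\Q(\zeta_p)$, and let
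$\DM(S)$ be the idempotent complete category of constructible Beilinson
motives over $S$ with coefficients in $E$. We use the six operations
\cite{cd}, and the $\ell$-adic realization, which commutes with them
\cite{ayoub}. We write $A\langle s\rangle=A(-s)[-2s]$, and $\int_SA=a_!A$ for the
structure map $a$ of $S$. If $S$ is smooth of dimension $n$, then
$M(S)\otimes E=(\int_S\one)(n)[2n]$.

If $u:X\to S$ and $v:Y\to S$ are proper, and $X$ and $Y$ are smooth of
dimension $s$, then
\begin{equation}\label{hom}
\Hom(u_*\one,v_*\one)\cong\CH_s(X\times_SY)\otimes E,
\end{equation}
compatibly with restriction to open subsets of $S$ \cite{jin}.

Fix a non-trivial character $\psi:\F_p\to E^\times$. For a function $\Phi$ on
$S$, let $e(\Phi)\in\DM(S)$ be the $\psi$-part of the direct image of $\one$
along the covering $z^p-z=\Phi$. Local systems with finite monodromy map to
$\DM(S)$ by a symmetric monoidal functor. Hence there are canonical
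isomorphisms $e(\Phi+\Psi)\cong e(\Phi)\otimes e(\Psi)$, compatible with
permutations of the summands, and $e(\Phi^p)\cong e(\Phi)$.

\begin{lemma}\label{linear}
Let $q:V\to S$ be a torsor under a vector bundle of rank $s$, and let $\Phi$ be
a function on $V$ of degree at most one along the fibers. Let $i:Z\to S$ be
the zero locus of its linear part, so that $\Phi$ descends to a function
$\Phi_Z$ on $Z$. Then $q_!e(\Phi)\cong i_*e(\Phi_Z)\langle s\rangle$.
\end{lemma}

\begin{proof}
By localization and base change, it suffices to treat the cases $Z=S$ and
$Z=\emptyset$. The first follows from the projection formula and
$q_!\one=\one\langle s\rangle$. In the second case $\Phi$ is, locally on $S$, a
coordinate on the fibers, so we have to show that $\int_{\A^1}e(t)=0$. The
curve $z^p-z=t$ is an affine line, hence
$\one\langle1\rangle\oplus\int_{\A^1}e(t)$ is a direct summand of
$\one\langle1\rangle$. Since $\End(\one\langle1\rangle)=E$ is a field, the second
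summand is zero.
\end{proof}

For a vector space $V$ with a non-degenerate symmetric pairing, the Fourier
transform $\cF_V$ is the endofunctor of $\DM(S\times V)$ with kernel
$e(v\cdot v')$. Lemma \ref{linear} gives
$\cF_V\cF_V\cong(-1)^*\langle\dim V\rangle$, so $\cF_V$ is an equivalence.

Let a finite group $W$ act on $S$. By an equivariant motive we mean an object
$A$ of the triangulated category $\DM(S)$, together with isomorphisms
$w^*A\to A$ satisfying the cocycle condition. An example is $e(\Phi)$ for an
invariant function $\Phi$. Tensor products, and the functors $u^*$ and $u_!$ for
equivariant maps $u$, preserve equivariant motives. The base change and
projection isomorphisms are equivariant. If $W$ acts trivially on $S$, we write
$A^\chi$ for the direct summand on which $W$ acts by the character $\chi$.

Now fix $m\geq2$, and put $W=S_m$ and $N=\binom m2$. Let $\g$ be the space of
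$m\times m$ matrices with the pairing $\tr(XY)$, and let $\ft=\A^m$ with its
standard pairing. The group $W$ permutes the coordinates of $\ft$ and acts
trivially on $\g$. The characteristic polynomial is a map $\g\to\ft/W$. Let
$\tilde\g$ be the variety of pairs $(X,V_\bullet)$, where $V_\bullet$ is a complete
flag stable under $X\in\g$. It is smooth of dimension $m^2$. We write
$\pi(X,V_\bullet)=X$, and $\nu(X,V_\bullet)\in\ft$ for the eigenvalues of $X$ on the
graded pieces. The map $\rho=(\pi,\nu):\tilde\g\to\g\times\ft$ is proper, and we put
$$\cK=\rho_*\one\in\DM(\g\times\ft).$$
Over the open set $\g^{rs}$ of matrices with distinct eigenvalues, $\rho$ is an
isomorphism onto the $W$-stable closed subscheme $\g^{rs}\times_{\ft/W}\ft$. Hence
$\cK$ has a tautological equivariant structure over $\g^{rs}\times\ft$.

\begin{lemma}\label{springer}
1) We have $\End(\cK)=E$, and the tautological equivariant structure extends
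uniquely to $\cK$.

2) For the induced action of $W$ on $\pi_*\one$, the unit map identifies $\one$
with the invariants $(\pi_*\one)^W$.
\end{lemma}

\begin{proof}
The pairs of flags in relative position $v\in W$ form an irreducible variety of
dimension $N+\ell(v)$. The matrices stabilizing both flags form a vector bundle
of rank $m+N-\ell(v)$ over it. Thus the Steinberg variety
$\tilde\g\times_\g\tilde\g$ is a finite union of irreducible varieties of
dimension $m^2$. Each of them meets the preimage of $\g^{rs}$, because two flags
have a common adapted basis. Consequently, for every closed subset $Z$ of the
Steinberg variety, restriction to $\g^{rs}$ is bijective on $\CH_{m^2}(Z)$.

By \eqref{hom}, restriction to $\g^{rs}$ is then bijective on
$\Hom(w^*\cK,\cK)$ for $w\in W$, and on $\End(\pi_*\one)$. This proves 1). For 2),
let $\eta:\one\to\pi_*\one$ be the unit, and let $\tau:\pi_*\one\to\one$ correspond
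to the fundamental class of $\tilde\g$. Then $\tau\eta=m!$ and
$\eta\tau=\sum_ww$. Indeed, both identities can be checked over $\g^{rs}$, where
$\pi$ is a $W$-torsor.
\end{proof}

For an equivariant motive $A$ on $\ft$, we obtain a motive
$$\cH(A)=(\mathrm{pr}_\g)_!\,(\cK\otimes\mathrm{pr}_\ft^*A)\in\DM(\g)$$
with an action of $W$. In particular $\cH(\one)=\pi_*\one$.

Let $e_1,\dots,e_m$ be the standard basis, and let $\g_j\subset\g$ be the space
of matrices which map each $e_b$ to a multiple of $e_{b+j}$. Here $e_b=0$ unless
$1\leq b\leq m$. Then $\g=\bigoplus_j\g_j$ and $\g_i\g_j\subset\g_{i+j}$. The trace
pairing is perfect between $\g_j$ and $\g_{-j}$, and zero between other pieces.
Let $\sigma\in\g_1$ be the shift $e_b\mapsto e_{b+1}$, and put
$$\cS=\sigma+\g_{\leq0}.$$

\begin{proposition}\label{rules}
There is a character $\epsilon$ of $W$ such that, for every equivariant motive
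$A$ on $\ft$ and every polynomial $f$, there are $W$-equivariant isomorphisms
\begin{enumerate}
\item $\cH\bigl(A\otimes e(\sum_jf(t_j))\bigr)\cong\cH(A)\otimes e(\tr f(X))$;
\item $\cF_\g\cH(A)\cong\cH(\cF_\ft A)\langle N\rangle\otimes\epsilon$;
\item $\int_\cS\cH(A)|_\cS\cong(\int_\ft A)\langle N\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
1) The motive $\cK$ is supported on the $W$-stable closed subscheme
$\g\times_{\ft/W}\ft$, on which the invariant functions $\sum_jf(t_j)$ and
$\tr f(X)$ agree.

2) We first compare the two partial Fourier transforms of $\cK$. The motive
$\cF_\g\cK$ is the direct image with compact support of $e(\tr XY)$ along
$$\tilde\g\times\g\to\g\times\ft,\qquad(X,V_\bullet,Y)\mapsto(Y,\nu(X,V_\bullet)).$$
For fixed $V_\bullet$ and $t=\nu(X,V_\bullet)$, the matrix $X$ runs through a torsor
under the $N$-dimensional space of matrices mapping each $V_j$ to $V_{j-1}$. The
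function $\tr XY$ is constant on this torsor exactly if $Y$ stabilizes
$V_\bullet$, and its value is then $t\cdot\nu(Y,V_\bullet)$. By Lemma \ref{linear},
$\cF_\g\cK$ is the direct image of $e(t\cdot\nu)\langle N\rangle$ along
$\pi\times\mathrm{id}:\tilde\g\times\ft\to\g\times\ft$. In other words,
$$\cF_\g\cK\cong(\cF_\ft\cK)\langle N\rangle.$$
Both sides are equivariant motives on $\g\times\ft$. Their endomorphism ring is
$E$, by Lemma \ref{springer} and because the Fourier transform is an
equivalence. Hence the two equivariant structures differ by a character
$\epsilon$. We now tensor with $\mathrm{pr}_\ft^*A$ and apply $(\mathrm{pr}_\g)_!$. By
base change and the projection formula, the left side becomes $\cF_\g\cH(A)$,
and the right side becomes $\cH(\cF_\ft A)\langle N\rangle$.

3) For $X\in\cS$, the vectors $e_1,Xe_1,\dots,X^{m-1}e_1$ are the columns of a
unipotent upper triangular matrix $u$, and $u^{-1}Xu$ is the companion matrix of
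the characteristic polynomial $P$ of $X$. This gives an isomorphism
$\cS\cong\A^N\times\ft/W$ over $\ft/W$. Moreover $k^m\cong k[T]/(P)$ as a module, so
the flags stable under $X$ correspond to the ordered factorizations of $P$ into
linear factors. The same holds over any $k$-algebra. Thus $\rho$ identifies
$\pi^{-1}(\cS)$ with $\cS\times_{\ft/W}\ft\cong\A^N\times\ft$, and
$\cK|_{\cS\times\ft}$ is the unit motive on this closed subscheme.

The equivariant structure on $\cK|_{\cS\times\ft}$ differs from the tautological
one by scalars, because $\A^N\times\ft$ is smooth and connected. The scalars are
$1$, as one sees over $\g^{rs}$. It remains to integrate over $\A^N$.
\end{proof}

\section{Proof of the main theorem}

We put
$$H_\psi=\int_{\A^n}e(F)\in\DM(k).$$
Decomposing the direct image of $\one$ along $X_F\to\A^n$, we obtain
\begin{equation}\label{split}
\tilde M(X_F)\otimes E\cong\bigoplus_{\psi\neq1}H_\psi(n)[2n].
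\end{equation}

\subsection{Tensor powers as matrix integrals}

On $\g^n$ we consider the function
$$\Phi(X_1,\dots,X_n)=\sum_{i=1}^n\tr f_i(X_i)+\sum_{i=1}^{n-1}\tr(X_iX_{i+1}),$$
and we define
$$I_m=\int_{\cS\times\g^{n-1}}e(\Phi).$$

\begin{proposition}\label{matrix}
Let $W$ act on $H_\psi^{\otimes m}$ by permuting the factors. Then
$$I_m\cong\bigl(H_\psi^{\otimes m}\bigr)^{\epsilon^{n-1}}\langle nN\rangle.$$
\end{proposition}

\begin{proof}
By descending induction on $i$, we define equivariant motives $A_i$ on $\ft$ and
motives $B_i$ on $\g$:
\begin{align*}
A_n&=e\Bigl(\sum_jf_n(t_j)\Bigr),&A_i&=\cF_\ft(A_{i+1})\otimes e\Bigl(\sum_jf_i(t_j)\Bigr),\\
B_n&=e(\tr f_n(X)),&B_i&=\cF_\g(B_{i+1})\otimes e(\tr f_i(X)).
\end{align*}
Unwinding the definitions gives $\int_\cS B_1=I_m$. It also identifies
$\int_\ft A_1$, equivariantly, with the integral of
$e(F(x^{(1)})+\dots+F(x^{(m)}))$ over $\ft^n=(\A^n)^m$. By the K\"unneth formula this
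is $H_\psi^{\otimes m}$ with its permutation action.

Lemma \ref{springer} 2) and Proposition \ref{rules} 1) show that
$B_n\cong\cH(A_n)^W$. Parts 1) and 2) of that proposition now give, by induction,
$$B_i\cong\cH(A_i)^{\epsilon^{n-i}}\langle(n-i)N\rangle.$$
We take $i=1$ and apply part 3).
\end{proof}

\subsection{The vanishing of the integral}

For $a\geq1$ and $c\in k^\times$ we put $\cS(a,c)=c\sigma^a+\g_{<a}$, so that
$\cS=\cS(1,1)$.

\begin{lemma}\label{band}
Let $f$ be a polynomial of degree $d\geq2$ with leading coefficient $\lambda$, and
let $b=a(d-1)$. For $X\in\cS(a,c)$ and $Z\in\g_{\leq-b}$ we have
$$\tr f(X+Z)=\tr f(X)+d\lambda c^{d-1}\tr(\sigma^bZ).$$
\end{lemma}

\begin{proof}
Expand $f(X+Z)$ into words in $X$ and $Z$. A word of length $l\leq d$ with
$s\geq1$ factors $Z$ lies in $\g_{\leq j}$, where
$$j=(l-s)a-sb=a(l-sd).$$
Its trace is zero unless $j\geq0$, that is, unless $s=1$ and $l=d$. There are $d$
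such words. In each of them only the leading term $c\sigma^a$ of $X$ contributes
to the trace, which is therefore $c^{d-1}\tr(\sigma^bZ)$.
\end{proof}

\begin{proposition}\label{vanish}
If $m>r$, then $I_m=0$.
\end{proposition}

\begin{proof}
Let $\lambda_i$ be the leading coefficient of $f_i$. We put $a_1=c_1=1$ and
$$a_{i+1}=a_i(d_i-1),\qquad c_{i+1}=-d_i\lambda_ic_i^{d_i-1}.$$
Then $a_1<a_2<\dots<a_{n+1}=r$, and all $c_i$ are non-zero because
$p\nmid d_i$. We define
$$\cT_i=c_i\sigma^{a_i}+\bigoplus_{-a_{i+1}<j<a_i}\g_j,$$
so that $\cS(a_i,c_i)=\cT_i\times\g_{\leq-a_{i+1}}$. For $1\leq i\leq n$, let $J_i$ be
the integral of $e(\Phi)$ over
$$\cT_1\times\dots\times\cT_{i-1}\times\cS(a_i,c_i)\times\g^{n-i}.$$
Thus $J_1=I_m$. We show that $J_i$ is a twist and shift of $J_{i+1}$ for $i<n$,
and that $J_n=0$.

Write the $i$th variable as $X_i+Z$, with $X_i\in\cT_i$ and
$Z\in\g_{\leq-a_{i+1}}$. If $i>1$, then $\tr(X_{i-1}Z)=0$, because
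$X_{i-1}\in\g_{\leq a_{i-1}}$ and $a_{i-1}<a_{i+1}$. With the convention $X_{n+1}=0$,
Lemma \ref{band} gives
$$\Phi(\dots,X_i+Z,\dots)=\Phi(\dots,X_i,\dots)
+\tr\bigl((X_{i+1}-c_{i+1}\sigma^{a_{i+1}})Z\bigr).$$
We integrate over $Z$ by Lemma \ref{linear}. The orthogonal complement of
$\g_{\leq-a_{i+1}}$ is $\g_{<a_{i+1}}$. Hence the linear part vanishes exactly if
$X_{i+1}\in\cS(a_{i+1},c_{i+1})$. For $i<n$ this proves the claim. For $i=n$ the
condition says that $c_{n+1}\sigma^r\in\g_{<r}$. This is false, because
$\sigma^r$ is a non-zero element of $\g_r$ if $m>r$. Hence $J_n=0$.
\end{proof}

\subsection{End of the proof}

We still have to identify the character. Fix a prime $\ell\neq p$, and let
$\cL_\psi$ denote the Artin--Schreier $\bar\Q_\ell$-sheaf. We recall the following
properties of the $\ell$-adic Fourier transform \cite[\S\S1.3, 2.3, 2.4]{laumon},
\cite[\S7.4]{katz}. Suppose that $\cE$ is lisse of rank $a$ on $\A^1$, and that all
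its slopes at infinity are equal to $s>1$. Then the Fourier transform of $\cE$
is concentrated in degree one. It is lisse of rank $a(s-1)$, and all its slopes
at infinity are $s/(s-1)$. If $k$ is finite and $\cE$ is pure of weight $w$, then
this sheaf is pure of weight $w+1$.

\begin{lemma}\label{ladic}
The direct image with compact support of $\cL_\psi(F+x_nt)$ on the $t$-line is
concentrated in degree $n$, where it is lisse of rank $r$. It is pure of weight
$n$ if $k$ is finite. In particular, the realization of $H_\psi[n]$ is a vector
space of dimension $r$ placed in degree zero.
\end{lemma}

\begin{proof}
The direct image is obtained from the constant sheaf by tensoring with
$\cL_\psi(f_i)$ and taking the Fourier transform, for $i=1,\dots,n$ in turn. By
induction, the sheaf after the $i$th step has rank $\prod_{j\leq i}(d_j-1)$,
weight $i$, and slopes $d_i/(d_i-1)$. Indeed, these slopes are less than
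$d_{i+1}$, so all slopes of its tensor product with $\cL_\psi(f_{i+1})$ are
$d_{i+1}$. The last statement concerns the stalk at $t=0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}}:
Take $m=r+1$. By Propositions \ref{matrix} and \ref{vanish}, either the
symmetric or the exterior $m$th power of $H_\psi$ vanishes. The same then holds
for $H_\psi[n]$. By Lemma \ref{ladic}, the symmetric power of $H_\psi[n]$ has
non-zero realization. Hence
$$\textstyle\bigwedge^{r+1}(H_\psi[n])=0.$$
The theorem follows from \eqref{split} and the formula for the exterior powers
of a direct sum. \hfill$\square$

\begin{corollary}\label{degenerate}
The motive of $X_F$ is finite dimensional for arbitrary polynomials
$f_1,\dots,f_n$.
\end{corollary}

\begin{proof}
The $H_\psi$ are conjugate over $\Q$, so it suffices to show that a symmetric or
an exterior power of $H_\psi$ vanishes. This can be checked over $\bar k$. We use
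induction on $n$, the case $n=0$ being trivial. Non-zero coefficients in front
of the terms $x_ix_{i+1}$ can be removed by rescaling the variables. Since
$e(\Phi^p)\cong e(\Phi)$, we can assume that each $f_i$ is constant or has degree
prime to $p$. If all degrees are at least $3$, we are done.

Suppose that some $f_i$ has degree at most one. Integration over $x_i$ imposes
a condition $x_{i-1}+x_{i+1}=c$, where $x_0=x_{n+1}=0$. For $n=1$, the result is
$0$ or $\one\langle1\rangle$. For $n>1$, it is $H'\langle1\rangle$, where $H'$ comes
from a chain with $n-2$ variables.

If $f_i$ has degree two, then $p$ is odd, and completing the square gives
$H_\psi\cong H'\otimes\int_{\A^1}e(x^2)$ for a chain with $n-1$ variables. The
symmetric square of the second factor vanishes, because the two propositions
also apply for $n=1$ and $d_1=2$. Finally, the property in question is stable
under tensor products \cite{kimura,ak}.
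\end{proof}

\section{Applications}

\subsection{Motivic theories}

Let $k=\F_q$. The Frobenius morphisms define an endomorphism $\Fr$ of the identity
functor of $\DM^{\rm eff}_{gm}(k,\Q)$. It is compatible with tensor products, and
equals $q^j$ on $\Q(j)$ \cite[\S8]{kahn2}.

We also need the Cayley--Hamilton theorem in a rigid $\Q$-linear tensor
category: if $\bigwedge^{s+1}M=0$, then every endomorphism $\varphi$ of $M$ satisfies
$$\sum_{i=0}^s(-1)^i\tr(\wedge^i\varphi)\,\varphi^{s-i}=0.$$
This is the partial trace, over the first $s$ factors, of the composition of
$\varphi^{\otimes s}\otimes1$ with the antisymmetrizer; see \cite[\S7.2]{ak}.

\medskip
\noindent{\it Proof of Theorem \ref{finite}}:
We apply this to the Frobenius of $\tilde M(X)[-n]$, with $s=(p-1)r$. Traces can
be computed in the realization, which has dimension $s$. Hence
$$P(\Fr)=0\quad\text{on }\tilde M(X),$$
where $P$ is the characteristic polynomial of Frobenius on
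$H^n(X_{\bar k},\Q_\ell)$. By Lemma \ref{ladic} and Poincar\'e duality, all roots of
$P$ have absolute value $q^{n/2}$.

Since $\Fr$ commutes with all morphisms, the groups $\Hom(\Q[i],\tilde M(X))$ are
killed by $P(1)\neq0$. Likewise the groups $\Hom(\tilde M(X),\Q(j)[i])$ are killed
by $P(q^j)$, which is non-zero for $2j\neq n$. The summand $\Q$ of $M(X)$
contributes only to $H_0^S(X,\Q)$ and $H^0(X,\Q(0))$. This proves 1) and 2).

For 3), we use $K_i(X)_\Q\cong\bigoplus_jH^{2j-i}(X,\Q(j))$. If $n$ is odd, there is
nothing more to show. If $n=2$, the only remaining group is
$H^1(X,\Q(1))=\mathcal O(X)^\times\otimes\Q$. It embeds into
$H^1(X_{\bar k},\Q_\ell(1))$, which vanishes by Lemma \ref{ladic} and duality.
\hfill$\square$

\subsection{Projective surfaces}

\begin{lemma}\label{tree}
Let $X$ be a smooth, affine and geometrically connected surface over the perfect
closure $K$ of a finitely generated field of characteristic $p$. Assume that
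$H^1(X_{\bar K},\Q_\ell)=0$ and that $H^2_c(X_{\bar K},\Q_\ell)$ is pure of weight two.
Let $Y$ be a smooth compactification of $X$ whose boundary $D$ has strict normal
crossings. Then $D_{\bar K}$ is a tree of rational curves.
\end{lemma}

\begin{proof}
The group $H^1(Y_{\bar K},\Q_\ell)$ injects into $H^1(X_{\bar K},\Q_\ell)=0$. Hence
$H^1(D_{\bar K},\Q_\ell)$ injects into $H^2_c(X_{\bar K},\Q_\ell)$. It has weights at
most one, so it vanishes. Finally, $D_{\bar K}$ is connected because $X$ is affine.
\end{proof}

Such a compactification exists by resolution of singularities for surfaces.

\medskip
\noindent{\it Proof of Theorem \ref{parshin}}:
By the blow-up formula and Quillen's computation of the $K$-theory of finite
fields, the conjecture is a birational invariant of smooth projective surfaces.
By transfer it can be checked over a finite extension. Lemmas \ref{ladic} and
\ref{tree} thus allow us to assume that $Y$ is a compactification of $X=X_F$ whose
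boundary $D$ is a tree of projective lines with rational nodes. Then $D$ is
stratified by a point and affine lines, so that $K_i'(D)_\Q=0$ for $i>0$. We
conclude by Theorem \ref{finite} 3) and the exact sequence
$$K'_i(D)\to K_i(Y)\to K_i(X).\eqno\square$$

\medskip
\noindent{\it Proof of Theorem \ref{global}}:
The group $\CH_0(Y)_\Q$ is a birational invariant, and it does not change under
purely inseparable extensions. We can therefore assume that $K$ is perfect, and
that $Y$ is a compactification as in Lemma \ref{tree} of the given affine surface
$X$. This surface is the generic fiber over the $t$-line, extended to $K$, of the
chain $\mathcal X$ over $\F_q$ defined by $f,g,h$. Theorem \ref{finite} 2) with
$n=3$ gives $\CH^2(\mathcal X)_\Q=0$, hence $\CH_0(X)_\Q=0$.

Apart from the top degree, the cohomology with compact support of $X$ is the sum,
over all $\psi\neq1$, of the generic stalks of the sheaves of Lemma \ref{ladic} for
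$n=2$, tensored with $\cL_\psi(h)$. So Lemma \ref{tree} applies, and
$\CH_0(D)_\Q=\Q$. The theorem follows from the exact sequence
$$\CH_0(D)\to\CH_0(Y)\to\CH_0(X)\to0.\eqno\square$$

\subsection{Other applications}

Let $V$ be a product of Artin--Schreier chains and smooth projective curves over
$\F_q$. Its motive is the sum of an Artin motive and of tensor products with at
least one factor of positive weight. On each such product, Frobenius satisfies a
polynomial all of whose roots have absolute value greater than one. Hence
$H_i^S(V,\Q)=0$ for $i>0$.

Suppose that a variety $X$ has an $l$-hyperenvelope $X_\bullet$ whose terms are
disjoint unions of such products. Then the descent spectral sequence of
\cite[Theorem 1.3]{descent} degenerates. The isomorphism
$$H_i^S(X,\Q)\cong H_i\bigl(H_0^S(X_\bullet,\Q)\bigr),$$
which is obtained there from Parshin's conjecture, therefore holds
unconditionally for $X$.

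\end{document}
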